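\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[An anisotropic Reilly formula]{An anisotropic Reilly formula and hypersurfaces of large constant mean curvature in homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an integral formula of Reilly type in which the Laplacian is replaced by an arbitrary elliptic operator, while the boundary enters only through its mean curvature. We use it to prove the Alexandrov theorem for large mean curvature in every region of a homogeneous space that carries a uniformly expanding vector field. This covers all homogeneous spaces of negative curvature and all Damek--Ricci spaces. In the complex, quaternionic and Cayley projective spaces it covers balls of radius less than $\pi/4$, and this radius is sharp. In any simply connected homogeneous space, non-spherical hypersurfaces whose constant mean curvature tends to infinity can condense only on a set that carries a stationary $1$-varifold.
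\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega\subset\mathbb R^n$ be a bounded domain whose boundary $\Sigma$ has constant mean curvature $H=n-1$. Throughout, $H$ is the trace of the second fundamental form. Alexandrov \cite{A} proved by reflection that $\Omega$ is a ball. Reilly \cite{R} gave another proof. He solved $\Delta u=n$ with $u|_\Sigma=0$, and combined his integral formula with the Minkowski formula for the position vector to obtain
\[
\int_\Omega|\nabla^2u-I|^2=0 .
\]
This argument uses the fact that the derivative of the position vector is a multiple of the identity. Most homogeneous spaces have neither reflections nor vector fields with this property.

In this paper we remove the restriction on the vector field. Let $S$ be any constant matrix. Let $u$ be any smooth function with $u<0$ in $\Omega$, and with $u=0$ and $\nabla u\neq0$ on $\Sigma$. Put
\[
t=\sqrt{|\nabla u|^2-2u},\qquad B=\nabla^2u-I,\qquad \omega=I-t^{-2}\,\nabla u\otimes\nabla u .
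\]
The Euclidean case of our formula is
\begin{equation}\label{euc}
\int_\Omega\frac1t\Big\{\tr(SB\omega B)+\tr(SB)\big[(n-1)(t-1)-\tr(\omega B)\big]\Big\}=0 .
\end{equation}
If $S$ is positive definite and $\tr(SB)=0$, the integrand is nonnegative, however far $S$ is from the identity. In a homogeneous space we prove \eqref{euc} with $S=\nabla X$ for an arbitrary vector field $X$. The error is small when $H$ is large, and it is \emph{quadratic} in $B$ and $t-1$. It can therefore be absorbed with no information about the area, diameter, curvature or topology of $\Sigma$.

From now on $M$ is a simply connected homogeneous Riemannian manifold of dimension $n\ge3$. Hypersurfaces are smooth, closed, connected and embedded, and are oriented so that $H\geq 0$. For large $H$ and each $p\in M$ there is a small, nearly round sphere $S_p(H)$ of constant mean curvature $H$ centered at $p$ (Lemma \ref{spheres}). These spheres are all congruent. We call them the \emph{standard spheres}. In rank one symmetric spaces and in Damek--Ricci spaces they are geodesic spheres.

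\begin{definition}
Let $\Lambda\ge1$. A smooth vector field $X$ is $\Lambda$-expanding on an open set if, at each point of the set, the least eigenvalue $\lambda_X$ of the symmetric part of $\nabla X$ is positive and
\[
|X|+|\nabla X|+|\nabla^2X|\le\Lambda\,\lambda_X .
\]
\end{definition}

For example, the gradient of a function with positive definite Hessian is $\Lambda$-expanding near any compact set, for some $\Lambda$. Our main result is the following.

\bigskip
\noindent{\bf Theorem A.} {\em For every $\Lambda\geq1$ there is $H_0=H_0(M,\Lambda)$ with the following property. Let $\Sigma\subset M$ have constant mean curvature $H\ge H_0$. If there is a $\Lambda$-expanding vector field on the $1/\Lambda$-neighborhood of $\Sigma$, then $\Sigma$ is a standard sphere.}
\bigskip

In negative curvature such a field exists on the whole space.

\bigskip
\noindent{\bf Theorem B.} {\em Let $M$ be a homogeneous space of negative sectional curvature or a Damek--Ricci space. There is $H_0(M)$ such that every hypersurface of constant mean curvature $H\ge H_0$ is a standard sphere.}
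\bigskip

Wang \cite{W} asked whether geodesic spheres are the only closed embedded hypersurfaces of constant mean curvature in rank one symmetric spaces. Extending work of Miquel \cite{M}, he proved this for Hopf hypersurfaces in complex hyperbolic space, and for Hopf hypersurfaces in complex projective space that miss a hyperplane. Theorem B removes the Hopf condition for large $H$ in the noncompact case. In the compact case we find the largest ball in which it can be removed for large $H$.

\bigskip
\noindent{\bf Theorem C.} {\em Let $M$ be $\mathbb{CP}^m$ or $\mathbb{HP}^m$ with $m\ge2$, or the Cayley plane, with sectional curvature in $[1,4]$.
\begin{enumerate}
\item If $\rho<\pi/4$, there is $H_0(M,\rho)$ such that every hypersurface of constant mean curvature $H\ge H_0$ in a ball of radius $\rho$ is a geodesic sphere.
\item If $\rho>\pi/4$, then for every sufficiently large $H$ a ball of radius $\rho$ contains a hypersurface of constant mean curvature $H$ that is not a sphere.
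\end{enumerate}}
\bigskip

In particular, missing a hyperplane is not enough without the Hopf condition. Wang also pointed out that in higher rank there was no evident candidate for such a theorem. There we obtain the following.

\bigskip
\noindent{\bf Theorem D.} {\em Let $M$ be a homogeneous space of nonpositive curvature, for instance a symmetric space of noncompact type of any rank. For every $R$ there is $H_0(M,R)$ such that every hypersurface of diameter at most $R$ and constant mean curvature $H\ge H_0$ is a standard sphere.}
\bigskip

Hypersurfaces of large constant mean curvature have been constructed near critical points of the scalar curvature \cite{Y,PX}, around closed geodesics \cite{MP}, and around minimal submanifolds \cite{MMP}. Mazzeo and Pacard \cite{MP} also proved, under additional hypotheses on the hypersurfaces, that a curve along which they condense is a geodesic. In homogeneous spaces no such hypotheses are needed.

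\bigskip
\noindent{\bf Theorem E.} {\em Let $\Sigma_k\subset M$ have constant mean curvature $H_k\to\infty$, and suppose that none of them is a standard sphere. If $\Sigma_k$ converges in Hausdorff distance to a compact set $\Gamma$, then $\Gamma$ contains the support of a nonzero stationary $1$-varifold. If $\Gamma$ lies in a smooth compact connected embedded curve, then $\Gamma$ is a closed geodesic.}
\bigskip

Homogeneity cannot be dropped. Butscher and Mazzeo \cite{BM} constructed closed chains of spheres along geodesic segments, held in place by the gradient of the scalar curvature. Non-spherical examples with large $H$ do occur in homogeneous spaces; see \cite{BP} and the recent tori of Liu and Ma in Berger hemispheres \cite{LM}.

Among earlier uniqueness results, the integral method was developed by Ros \cite{Ro} and carried to warped products by Brendle \cite{Br}. Kalaj \cite{K} recently solved the isoperimetric problem in the rank one spaces of noncompact type. We assume neither minimality nor stability. On the other hand, all our results require $H$ to be large. We do not settle Wang's question for the remaining values of $H$, nor the case of unbounded diameter in higher rank.

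Two classical ideas enter the proof besides Reilly's. The function $t^2$ is Weinberger's auxiliary function \cite{We}, and Lemma \ref{beta} starts from a linearized form of the flux formula of Korevaar, Kusner and Solomon \cite{KKS}.

Section 2 constructs the standard spheres and a conservation law attached to them. Section 3 contains the integral formula. In Section 4 we solve a Dirichlet problem and prove Theorem A. Theorems B, C and D are proved in Section 5, and Theorem E in Section 6.

\section{Small spheres in a homogeneous space}

Put $r=(n-1)/H$ and multiply the metric by $r^{-2}$. In Sections 2--4 we use this rescaled metric, so that $H=n-1$. We take $r$ small, depending only on $M$ and $\Lambda$. Constants $C$ and those implied by $O(\cdot)$ also depend only on $M$ and $\Lambda$.

In normal coordinates centered at any point, the metric is $\delta_{ij}+O(r^2)$ on the ball of radius $20$, together with any fixed number of derivatives. In this section the estimates $O(r^2)$ always include derivatives.

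Let $G$ be the identity component of the isometry group. It acts transitively. Hence every $\xi\in T_pM$ is the value at $p$ of a Killing field $K$ with
\begin{equation}\label{killing}
|\nabla K|\le Cr|\xi|\quad\text{on the ball of radius $20$ about $p$,}
\end{equation}
and with higher derivatives bounded in the same way. We will use the following consequence. Let $h(x,p)$ be a $G$-invariant tensor field defined for $d(x,p)<4$. If $h$ and its derivatives in $x$ are $O(r^2)$, then so are its derivatives in $p$, because the Lie derivative of $h$ along $(K,K)$ vanishes.

The first lemma is a standard construction; compare \cite{Y,PX}.

\begin{lemma}\label{spheres}
There is a smooth $G$-equivariant family of hypersurfaces
\[
S_p=\{\exp_p((1+f_p(\theta))\theta):\ \theta\in T_pM,\ |\theta|=1\},\qquad f_p=O(r^2),
\]
each of constant mean curvature $n-1$.
\end{lemma}

\begin{proof}
At $r=0$ and $f=0$, the linearization of the mean curvature is $-(\Delta+n-1)$ on the unit sphere. Its kernel and cokernel are the linear functions. The implicit function theorem gives a unique small $f_p$, orthogonal to the linear functions, such that the mean curvature is $n-1+\langle\xi,\theta\rangle$ for some $\xi\in T_pM$. Moreover $f_p=O(r^2)$. Uniqueness gives equivariance, and hence smoothness in $p$.

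Let $K$ be the Killing field of \eqref{killing} with $K(p)=\xi$. Its flow preserves area and volume, so
\[
0=\int_{S_p}\langle\xi,\theta\rangle\langle K,\nu\rangle=(c_n+O(r))|\xi|^2
\]
with $c_n>0$. Thus $\xi=0$.
\end{proof}

These are the standard spheres. If geodesic spheres have constant mean curvature, the uniqueness in this proof shows that $S_p$ is a geodesic sphere.

Let $D_p$ be the small closed domain bounded by $S_p$. Let $\varrho_p$ be the signed distance from $S_p$, negative in $D_p$. For $d=d(x,p)<4$ define
\[
\varphi(x,p)=\begin{cases}\tfrac12(d^2-1),& d\le 1/3,\\ \varrho_p+\tfrac12\varrho_p^2,& d\ge1/2,\end{cases}
\]
and interpolate with a fixed cutoff function of $d$. The two expressions differ by $O(r^2)$ for $d\geq 1/3$. So in normal coordinates centered at any nearby point,
\begin{equation}\label{phi}
\varphi(x,p)=\tfrac12(|x-p|^2-1)+O(r^2).
\end{equation}
We write $\nabla\varphi$ and $\nabla^2\varphi$ for derivatives in $x$. By construction,
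\[
D_p=\{\varphi(\cdot,p)\le0\},\qquad |\nabla\varphi|\le1\text{ on }D_p,\qquad |\nabla\varphi|=1\text{ on }S_p .
\]

The next lemma assigns a center $p$ and a scale $t$ to the $1$-jet of a nonpositive function.

\begin{lemma}\label{jet}
Let $x\in M$, $u\le0$ and $q\in T_xM$, with $(u,q)\ne(0,0)$. There is a unique pair $(p,t)$ with $x\in D_p$ and $t>0$ such that
\[
u=t^2\varphi(x,p),\qquad q=t\,\nabla\varphi(x,p).
\]
It depends smoothly on $(x,u,q)$, and $t^2\le2(|q|^2-2u)$.
\end{lemma}

\begin{proof}
By \eqref{phi} the map $p\mapsto\nabla\varphi(x,p)$ has a smooth inverse $a\mapsto p(a)$ for $|a|\le3$, and
\[
2\varphi(x,p(a))=|a|^2-1+\varepsilon(a),\qquad \varepsilon=O(r^2).
\]
A solution has $a=q/t$ and $|a|\le1$, so the system reduces to
\[
2u=|q|^2-t^2+t^2\varepsilon(q/t).
\]
For $t>|q|/2$ the right side has derivative $-2t(1+O(r^2))$ and tends to $-\infty$. Its limit as $t\downarrow|q|/2$ exceeds $2u$. So there is exactly one root, and it is nondegenerate. The bound on $t$ follows from the equation.
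\end{proof}

For $\xi\in T_pM$ put $v_\xi(x)=-d_p\varphi(x,p)(\xi)$. On $S_p$ this is the normal velocity of the family as $p$ moves in the direction $\xi$. All the spheres have the same mean curvature, so $v_\xi$ lies in the kernel of the Jacobi operator of $S_p$. Consequently the tangent field
\[
W(\xi,\zeta)=v_\xi\nabla^{S_p}v_\zeta-v_\zeta\nabla^{S_p}v_\xi
\]
is divergence free on $S_p$. We extend this conservation law to the interior. Write $(\xi\wedge\zeta)^{ij}=\xi^i\zeta^j-\zeta^i\xi^j$.

\begin{lemma}\label{beta}
There is a smooth $G$-equivariant family of skew tensor fields $\beta(\xi,\zeta)$ on $\{x:d(x,p)<2\}$, bilinear in $\xi,\zeta\in T_pM$, such that
\[
\nabla_j\beta^{ij}=0,\qquad \nu_i\beta^{ij}=W^j\ \text{ on }S_p,\qquad
\beta(\xi,\zeta)=\xi\wedge\zeta+O(r^2)|\xi||\zeta| .
\]
The last estimate holds in normal coordinates centered at any nearby point, and includes derivatives in $x$ and $p$.
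\end{lemma}

\begin{proof}
Under the Hodge star, divergence free skew tensors correspond to closed $(n-2)$-forms. The boundary condition prescribes the pullback to $S_p$ to be the $(n-2)$-form $w$ dual to $W$. This form is closed because $W$ is divergence free.

Let $\beta_0$ be the form with constant coefficients, in normal coordinates at $p$, that corresponds to $\xi\wedge\zeta$ at $p$. In Euclidean space $v_\xi=\langle\xi,\nu\rangle$ on $S_p$, so
\[
W=\langle\xi,\nu\rangle\zeta-\langle\zeta,\nu\rangle\xi
\]
and $\beta_0$ has the required pullback. In general, by \eqref{phi}, $w-\beta_0|_{S_p}$ is a closed form of size $O(r^2)|\xi||\zeta|$.

Since $n\ge3$, we have $H^{n-2}(S^{n-1})=0$. So this form has a unique coexact primitive $\mu$, which has the same size by elliptic estimates. Extend $\mu$ by radial projection, multiply it by a fixed cutoff function of $d$ that equals $1$ near $d=1$ and vanishes near $d=0$, and add its exterior derivative to $\beta_0$.

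The construction is equivariant. The bounds on derivatives in $p$ therefore follow from the remark after \eqref{killing}.
\end{proof}

\section{An integral formula}

Let $\Omega$ be a precompact domain whose boundary $\Sigma$ has mean curvature $n-1$ for the outer normal $\nu$. Let $X$ be a vector field on the $4$-neighborhood of $\Omega$, and let $S=\nabla X$. Suppose there is a smooth positive function $\lambda$ such that
\begin{equation}\label{X}
|X|\le Cr^{-1}\lambda,\qquad |S|\le C\lambda,\qquad |\nabla S|+|\nabla\lambda|\le Cr\lambda .
\end{equation}
In particular $\lambda$ changes by at most a factor $2$ over distances at most $4$.

Let $u\in C^\infty(\overline\Omega)$ satisfy $u<0$ in $\Omega$, and $u=0$ and $\nabla u\ne0$ on $\Sigma$. Lemma \ref{jet} gives smooth maps $F:\overline\Omega\to M$ and $t:\overline\Omega\to(0,\infty)$ with
\begin{equation}\label{Ft}
u=t^2\varphi(x,F(x)),\qquad \nabla u=tN,\qquad N:=\nabla\varphi(x,F(x)).
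\end{equation}
With the convention $(a\otimes b)(Y)=\langle b,Y\rangle a$, set
\[
B=\nabla^2u-\nabla^2\varphi(x,F(x)),\qquad \omega=I-N\otimes N .
\]
Both are symmetric, and $0\le\omega\le I$.

\begin{theorem}\label{formula}
We have $|\nabla t|+t|dF|\le C(|B|+|t-1|)$, and
\begin{equation}\label{id}
\int_\Omega\frac1t\Big\{\tr(SB\omega B)+\tr(SB)\big[(n-1)(t-1)-\tr(\omega B)\big]+\mathcal E\Big\}=0,
\end{equation}
where $|\mathcal E|\le Cr\lambda\,\big(|B|^2+(t-1)^2\big)$.
\end{theorem}

In $\mathbb R^n$ with $X$ linear, all the error terms below vanish and we obtain \eqref{euc}.

To prove the theorem we construct two vector fields with no flux through $\Sigma$. Use local coordinates $p^\alpha$ on the target of $F$, and write $v_\alpha=v_{\partial_\alpha}$. Put
\[
E=\nabla N-\nabla^2\varphi=-\nabla v_\alpha\otimes\nabla F^\alpha .
\]
Define
\[
P^j=\partial_iF^\alpha\;\beta^{ij}\big(X(F),\partial_\alpha\big),\qquad
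Q=EX-(\tr E)X .
\]
Here $\varphi$, $v_\alpha$ and $\beta$ are evaluated at $(x,F(x))$, and in $Q$ the field $X$ is evaluated at $x$. Neither field depends on the choice of coordinates.

\begin{lemma}\label{flux}
$\langle P,\nu\rangle=\langle Q,\nu\rangle=0$ on $\Sigma$.
\end{lemma}

\begin{proof}
On $\Sigma$ we have $\varphi(x,F(x))=0$ and $N=\nu$. Thus $S_{F(x)}$ is tangent to $\Sigma$ at $x$. Differentiating the first identity along $\Sigma$ gives
\begin{equation}\label{b1}
v_\alpha\nabla^\Sigma F^\alpha=0 .
\end{equation}
The tangential traces of $\nabla N$ and $\nabla^2\varphi$ are the mean curvatures of $\Sigma$ and $S_{F(x)}$. These are equal, so
\begin{equation}\label{b2}
\tr_\Sigma E=-\langle\nabla v_\alpha,\nabla^\Sigma F^\alpha\rangle=0 .
\end{equation}
Finally, $|N|=1$ on $\Sigma$ and $|\nabla\varphi|=1$ on $S_{F(x)}$. Hence $\langle EY,\nu\rangle=0$ for every $Y$ tangent to $\Sigma$.

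It follows that $\langle Q,\nu\rangle=-\langle X,\nu\rangle\tr_\Sigma E=0$. By Lemma \ref{beta}, with $\xi=X(F)$,
\[
\langle P,\nu\rangle=-v_\xi\langle\nabla v_\alpha,\nabla^\Sigma F^\alpha\rangle+\langle\nabla v_\xi,\,v_\alpha\nabla^\Sigma F^\alpha\rangle .
\]
This vanishes by \eqref{b1} and \eqref{b2}.
\end{proof}

For endomorphisms $A_1,A_2$ write
\[
\sigma(A_1,A_2)=\tr(A_1A_2)-\tr A_1\tr A_2 .
\]

\begin{lemma}\label{div}
In $\Omega$ we have
\begin{align*}
\dv P&=\sigma(SE,E)+O(r)\lambda|E|^2,\\
\dv Q&=\sigma(S,E)+O(r)\lambda|E|,\\
P+Q&=ESN-(\tr E)SN+O(r)\lambda|E| .
\end{align*}
\end{lemma}

\begin{proof}
Use normal coordinates centered at the given point, for both $x$ and $p$. By \eqref{phi},
\[
\nabla v_\alpha=\partial_\alpha+O(r^2),\qquad E=-dF+O(r^2)|dF|,\qquad N=x-F+O(r^2).
\]
By \eqref{X}, on the ball of radius $2$ we have $\partial_\gamma X^i=S^i_\gamma+O(r)\lambda$, where $S$ is taken at the center. Also, an error $O(r^2)$ multiplied by $|X|$ is $O(r)\lambda$.

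Write $\beta_\alpha(x,p)=\beta(X(p),\partial_\alpha)$. The second derivatives of $F$ drop out of $\dv P$ because $\beta_\alpha$ is skew. The term linear in $dF$ drops out because $\beta_\alpha$ is divergence free in $x$. What remains is
\[
\dv P=\partial_iF^\alpha\,\partial_jF^\gamma\,\frac{\partial\beta_\alpha^{ij}}{\partial p^\gamma},
\qquad
\frac{\partial\beta_\alpha^{ij}}{\partial p^\gamma}=S^i_\gamma\delta^j_\alpha-\delta^i_\alpha S^j_\gamma+O(r)\lambda .
\]
This gives the first formula.

Next, $Q^j=-\partial_iF^\alpha\,(X\wedge\nabla v_\alpha)^{ij}$. Again the second derivatives of $F$ drop out of the divergence. So does the term quadratic in $dF$, since $\partial v_\alpha/\partial p^\gamma$ is symmetric in $\alpha$ and $\gamma$. The linear term is computed from
\[
\nabla_j(X\wedge\nabla v_\alpha)^{ij}=S^i_\alpha-\delta^i_\alpha\tr S+O(r)\lambda .
\]
This gives the second formula.

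Lastly, $P=-EX(F)+(\tr E)X(F)+O(r)\lambda|E|$ and $X(x)-X(F)=SN+O(r)\lambda$. This gives the third.
\end{proof}

\begin{proof}[Proof of Theorem \ref{formula}]
Differentiating $\nabla u=tN$ gives
\begin{equation}\label{Beq}
B=tE+(t-1)I+N\otimes\nabla t+O(r^2)|t-1| .
\end{equation}
Now differentiate $u=t^2\varphi(x,F(x))$ and divide by $t$. Since
\[
-v_\alpha\nabla F^\alpha=E^TN+O(r^2)|E|,\qquad 2\varphi=|N|^2-1+O(r^2),
\]
we get
\[
tE^TN+(t-1)N+(|N|^2-1)\nabla t=O(r^2)\big(t|E|+|\nabla t|\big).
\]
Apply the transpose of \eqref{Beq} to $N$. Because $B$ is symmetric, comparison with the last equation gives
\[
\nabla t=BN+O(r^2)\big(t|E|+|\nabla t|+|t-1|\big).
\]
Put $\mu=|B|+|t-1|$. For small $r$, this relation and \eqref{Beq} imply $t|E|+|\nabla t|\le C\mu$, which is the first assertion. They also give
\begin{equation}\label{Eeq}
tE=\omega B-(t-1)I+O(r^2)\mu .
\end{equation}

Let $Y=tP+(t-1)Q$. By Lemma \ref{flux}, $\int_\Omega\dv Y=0$. We have
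\[
\dv Y=t\dv P+(t-1)\dv Q+\langle\nabla t,P+Q\rangle ,
\]
and
\[
\langle\nabla t,\,ESN-(\tr E)SN\rangle=\sigma\big(S(N\otimes\nabla t),E\big).
\]
So Lemma \ref{div}, \eqref{Beq} and \eqref{Eeq} yield
\begin{align*}
t\dv Y&=\sigma\Big(S\big[tE+(t-1)I+N\otimes\nabla t\big],\,tE\Big)+O(r)\lambda\mu^2\\
&=\sigma\big(SB,\ \omega B-(t-1)I\big)+O(r)\lambda\mu^2\\
&=\tr(SB\omega B)+\tr(SB)\big[(n-1)(t-1)-\tr(\omega B)\big]+O(r)\lambda\mu^2 .
\end{align*}
Dividing by $t$ and integrating proves \eqref{id}.
\end{proof}

\section{A Dirichlet problem and the main theorem}

Let $\Sigma$ and $X$ be as in Theorem A, and rescale as in Section 2. Since $M$ is simply connected, $\Sigma$ separates it. Let $\Omega$ be the side for whose outer normal the mean curvature is $n-1$.

The curvature of $M$ is $O(r^2)$. By Riccati comparison, every inward normal geodesic from $\Sigma$ has a focal point before distance $2$. Hence $\Omega$ lies within distance $2$ of $\Sigma$ and is precompact. For $r\le1/(10\Lambda)$ the field $X$ is defined on the $4$-neighborhood of $\Omega$.

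The endomorphism $S=\nabla X$ is unchanged by the rescaling. Put $\lambda=\tr S/(n\Lambda)$. Then $\lambda_X/\Lambda\le\lambda\le\lambda_X$. So \eqref{X} holds, and
\begin{equation}\label{pos}
\langle SY,Y\rangle\ge\lambda|Y|^2\quad\text{for all }Y .
\end{equation}
We choose $u$ so that the second term of \eqref{id} controls $t-1$.

\begin{proposition}\label{pde}
There is $u\in C^\infty(\overline\Omega)$, with $u<0$ in $\Omega$ and with $u=0$ and $\nabla u\neq0$ on $\Sigma$, such that
\begin{equation}\label{eq}
\tr(SB)=\lambda\,(t-1).
\end{equation}
\end{proposition}

\begin{proof}
Let $Lu=\tr(S\nabla^2u)$. This is a linear elliptic operator with smooth coefficients. Equation \eqref{eq} reads $Lu=f(x,u,\nabla u)$, where
\[
f(x,u,q)=\tr\big(S\nabla^2\varphi(x,p)\big)+\lambda(t-1)
\]
and $(p,t)$ is given by Lemma \ref{jet}. The function $f$ is smooth for $u\le0$ and $(u,q)\ne(0,0)$. In this proof only, the constants $c_i$ may depend on $\Omega$ and $X$.

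Since $\tr S\ge n\lambda$ and $t>0$, we have
\begin{equation}\label{f}
\lambda\le f\le c_1\big(1+|q|+|u|^{1/2}\big).
\end{equation}
Choose locally Lipschitz functions $f_k$, defined for all $(u,q)$, that satisfy \eqref{f} and equal $f$ when $u\le0$ and $|q|^2+|u|\ge1/k$.

Suppose $Lu=sf_k(x,u,\nabla u)$ with $0\le s\le1$ and $u|_\Sigma=0$. By \eqref{f} we can write this as
\[
Lu-\langle b,\nabla u\rangle=h,\qquad |b|\le c_1,\qquad |h|\le c_1(1+|u|^{1/2}).
\]
The maximum principle gives $\sup|u|\le c_2(1+\sup|u|^{1/2})$, so $u$ is bounded. The $W^{2,\ell}$ estimates with $\ell>n$ and interpolation then bound $u$ in $C^{1,\alpha}(\overline\Omega)$. These bounds are independent of $s$ and $k$. By the Leray--Schauder theorem there is a solution $u_k$ for $s=1$. See \cite[Chapters 3, 9 and 11]{GT} for these tools.

Let $u_0$ solve $Lu_0=\lambda$ with $u_0|_\Sigma=0$. The maximum principle and the Hopf lemma give
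\[
u_k\le u_0\le-c_3\,d(\cdot,\Sigma),\qquad c_3>0 .
\]
Thus $|\nabla u_k|\ge c_3$ on $\Sigma$. The uniform $C^{1,\alpha}$ bound now implies $|\nabla u_k|^2+|u_k|\ge c_4>0$ on $\overline\Omega$, independently of $k$. For large $k$, therefore, $u_k$ solves \eqref{eq}. It is smooth by Schauder theory.
\end{proof}

\begin{proof}[Proof of Theorem A]
Apply Theorem \ref{formula} to the function of Proposition \ref{pde}, and put $\tau=\tr(B\omega B)$.

The matrix $B\omega B$ is symmetric and nonnegative, so \eqref{pos} gives $\tr(SB\omega B)\ge\lambda\tau$. Since $0\le\omega\le I$, we also have $|\tr(\omega B)|\le\sqrt{n\tau}$. Using \eqref{eq} and $n\geq 3$,
\begin{align*}
&\tr(SB\omega B)+\tr(SB)\big[(n-1)(t-1)-\tr(\omega B)\big]\\
&\qquad\ge\lambda\Big(\tau+(n-1)(t-1)^2-|t-1|\sqrt{n\tau}\Big)\\
&\qquad\ge\frac\lambda2\big(\tau+(t-1)^2\big).
\end{align*}

Choose an orthonormal basis $e_1,\dots,e_n$ with $N=|N|e_1$. Then $\tau\ge\sum_{i\ge2}|Be_i|^2$. As $B$ is symmetric, $\tau$ controls every entry of $B$ except $B_{11}$. This last entry is controlled by \eqref{eq}, because $S_{11}\ge\lambda$ and $|S|\le C\lambda$. Hence
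\[
|B|^2\le C\big(\tau+(t-1)^2\big).
\]

For $r$ small, depending only on $M$ and $\Lambda$, the error $\mathcal E$ is therefore absorbed, and \eqref{id} gives
\[
\int_\Omega\frac\lambda t\big(|B|^2+(t-1)^2\big)\le0 .
\]
So $B=0$ and $t=1$. By the first assertion of Theorem \ref{formula}, $dF=0$. Thus $F$ is a constant $p$ and $u=\varphi(\cdot,p)$. It follows that $\Sigma\subset S_p$, and hence $\Sigma=S_p$.
\end{proof}

\section{Uniqueness results in homogeneous spaces}

We return to the original metric.

\begin{proof}[Proof of Theorem B]
By Heintze's theorem \cite{He}, a homogeneous space of negative curvature is isometric to a simply connected solvable Lie group with a left invariant metric of the following kind. Its Lie algebra is an orthogonal sum $\mathfrak n\oplus\mathbb RA$, where $\mathfrak n$ is the derived algebra and $|A|=1$. The symmetric part $D$ of $\operatorname{ad}A|_{\mathfrak n}$ is positive definite. Damek--Ricci spaces have this form by definition, with $D$ having eigenvalues $1/2$ and $1$ \cite{DR}.

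The left invariant field $-A$ is the gradient of a homomorphism $b$ to $\mathbb R$. By the Koszul formula, $\nabla^2b$ equals $D$ on $\mathfrak n$ and annihilates $A$. So $X=\nabla e^b$ has
\[
\nabla X=e^b(A\otimes A+D)>0 .
\]
The tensors $e^{-b}\nabla^kX$ are left invariant for all $k\ge0$. Hence $X$ is $\Lambda$-expanding on all of $M$ for some $\Lambda$, and Theorem A applies.
\end{proof}

Damek--Ricci spaces are harmonic \cite{DR}, so their standard spheres are geodesic spheres.

\begin{proof}[Proof of Theorem D]
Let $d$ be the distance from a point of $\Sigma$, and let $X=\nabla(d^2/2)$. This field is smooth, and $\nabla X\ge I$ by Hessian comparison. So it is $\Lambda$-expanding on the ball of radius $R+1$. By homogeneity $\Lambda$ depends only on $M$ and $R$. Now apply Theorem A.
\end{proof}

\begin{proof}[Proof of Theorem C]
(1) Let $d$ be the distance from the center of the ball. The Hessian of $\sin^2d$ has eigenvalue $2\cos2d$ along the projective line through the center, and $2\cos^2d$ in the orthogonal directions. It is positive definite for $d<\pi/4$. So $\nabla\sin^2d$ is $\Lambda$-expanding on a ball of radius slightly larger than $\rho$, and Theorem A applies.

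(2) A projective line is a totally geodesic round sphere of radius $1/2$ and dimension at least $2$. Let $\gamma$ be a great circle of it lying in the equator. This is a closed geodesic of length $\pi$, at constant distance $\pi/4$ from the pole. It suffices to construct thin tubes of constant mean curvature about $\gamma$.

Let $T_s$ be the transvections along $\gamma$. For small $\varepsilon>0$ and a small function $f$ on the unit sphere $S^{n-2}$ of $\gamma'(0)^\perp$, consider the hypersurface
\[
(s,\theta)\longmapsto T_s\exp_{\gamma(0)}\big(\varepsilon(1+f(\theta))\theta\big).
\]
Its mean curvature $H$ depends only on $\theta$. If $f$ is even, the geodesic symmetry at $\gamma(0)$ preserves the hypersurface, so $H$ is even too.

The map $(\varepsilon,f)\mapsto\varepsilon H$, from $C^{2,\alpha}$ to $C^{\alpha}$, extends smoothly to $\varepsilon=0$. There it is the mean curvature of a Euclidean cylinder. Its derivative in $f$ at $(0,0)$ is $-(\Delta+n-2)$, which is invertible on even functions. So for each small $\varepsilon$ there is a unique small even $f$ with $H=(n-2)/\varepsilon$.

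The isometry $T_\pi$ fixes $\gamma$ pointwise and commutes with every $T_s$. By uniqueness it preserves $f$. The hypersurface therefore closes up to an embedded $S^{n-2}$-bundle over $\gamma$. This is not a sphere, and for small $\varepsilon$ it lies in the ball of radius $\rho$ about the pole.
\end{proof}

\section{Condensation of hypersurfaces}

Let $U\Gamma$ be the set of unit tangent vectors of $M$ based at points of a compact set $\Gamma$. A $1$-varifold supported in $\Gamma$ can be represented by a finite positive measure $V$ on $U\Gamma$. It is stationary if
\begin{equation}\label{stat}
\int_{U\Gamma}\langle\nabla_eX,e\rangle\,dV(e)=0
\end{equation}
for every smooth vector field $X$.

\begin{proof}[Proof of Theorem E]
Suppose some $X$ satisfies $\langle\nabla_eX,e\rangle>0$ on $U\Gamma$. By compactness, $X$ is $\Lambda$-expanding on the $2/\Lambda$-neighborhood of $\Gamma$ for some $\Lambda$. By Theorem A, $\Sigma_k$ is then a standard sphere for large $k$, contrary to assumption.

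So the functions $e\mapsto\langle\nabla_eX,e\rangle$ form a linear subspace of $C(U\Gamma)$ that misses the open convex cone of positive functions. The Hahn--Banach theorem gives a nonzero positive functional vanishing on this subspace. By the Riesz theorem it is a measure $V$ satisfying \eqref{stat}.

Now suppose that $\Gamma$ lies in a compact connected embedded curve $c$, with arclength $s$ and unit tangent $T$. If $c$ has endpoints, extend it slightly.

Take $X=\frac12\nabla d(\cdot,c)^2$ near $\Gamma$. On $\Gamma$ we have $\langle\nabla_eX,e\rangle=|e^\perp|^2$. So $V$ is carried by the vectors $\pm T$, and it defines a nonzero measure $m$ on $c$.

Taking $X=hT$ along $c$ gives $\int h'\,dm=0$ for every smooth $h$. This is impossible on an arc. On a closed curve it forces $m$ to be a positive multiple of $ds$, so $\Gamma=c$.

Finally, taking $X$ normal along $c$ gives $\int\langle X,\nabla_TT\rangle\,ds=0$ for all such $X$. Hence $c$ is a closed geodesic.
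\end{proof}

\end{document}
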